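\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[title]{appendix}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\Ex}{\mathbb{E}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\Rem}{\mathcal{R}}
\newcommand{\sens}{\operatorname{sens}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\title{Depoissonization by Counting Pivotal Points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For statistics of a random sample, depoissonization to all orders follows from
a single first-order condition on the Poisson model. Call a sample point
pivotal if its deletion changes the statistic. If the number of pivotal points
is stochastically dominated by $W$ at all intensities between $n/2$ and $n$,
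then $k$ terms of the Poisson--Charlier expansion give the law of the statistic
at sample size $n$ within $O_k(n^{-k/2}\Ex W^k)$ in total variation. No
monotonicity, recurrence or formula is needed. The order of the bound is
attained for every even $k$, and the threshold $\sqrt n$ for $W$ is exact. When
the number of pivotal points is bounded, the complex-plane conditions of
Jacquet and Szpankowski hold automatically.

As a consequence, every property of an independent sample that is expressible
in first-order logic can be depoissonized to all orders, uniformly in the
sampling law. The proofs rest on a combinatorial inequality that bounds
differences of every order by first differences. It also yields the moment
inequality for Boolean functions conjectured by Gopalan, Servedio, Tal and
Wigderson.
\end{abstract}

\noindent\emph{MSC 2020 Subject Classifications}: Primary 60C05, 41A60;
secondary 68Q87, 06E30.

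\noindent\emph{Key words}: Depoissonization, Poisson--Charlier expansion,
pivotal points, sensitivity, digital trees.

\section{Introduction}
\subsection{Background and motivation}
Let $(A_m)_{m\ge0}$ be a real sequence with an entire exponential generating
function, and let
\[
f(z)=e^{-z}\sum_{m\ge0}A_m\frac{z^m}{m!}
\]
be its Poisson transform. Thus $f(x)=\Ex A_{\eta(x)}$ for $x>0$, where
$\eta(x)$ is a Poisson variable with mean $x$. Often $f$ is the accessible
object, and one wants to return to $A_n$. The standard device is the
Poisson--Charlier expansion, whose remainder after $k$ terms is
\[
\Rem_k(n):=A_n-\sum_{j<k}\frac{f^{(j)}(n)}{j!}\,\tau_j(n),
\qquad
\sum_{j\ge0}\frac{\tau_j(n)}{j!}z^j=\bigl((1+z)e^{-z}\bigr)^n .
\]
Here $\tau_j$ is a polynomial of degree at most $j/2$, with $\tau_0=1$,
$\tau_1=0$ and $\tau_2(n)=-n$.

Two general theorems bound this remainder. Jacquet and Szpankowski \cite{JS}
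obtain $\Rem_{2r}(n)=O(n^{\alpha-r})$ provided that, for some
$\varepsilon,\delta>0$,
\begin{equation}\label{eq:JS}
f(z)=O(|z|^\alpha)\quad(|\arg z|\le\varepsilon),\qquad
e^zf(z)=O(e^{(1-\delta)|z|})\quad(|\arg z|\ge\varepsilon).
\end{equation}
Zacharovas \cite{Z} replaces these conditions by an average of differences.
Put $\Delta A_m=A_{m+1}-A_m$. Then $f^{(k)}$ is the Poisson transform of
$(\Delta^kA_m)$, and we write
\[
E(f^{(k)};x):=e^{-x}\sum_{m\ge0}|\Delta^kA_m|\frac{x^m}{m!}.
\]

\begin{thm}[{\cite[Theorem 1.2]{Z}}]\label{thm:Z}
For all integers $n\ge2$ and $k\ge1$,
\[
|\Rem_k(n)|\le33\,n^{k/2}E(f^{(k)};n).
\]
\end{thm}

Both results ask for information that the Poisson model does not readily
supply. The first needs $f$ at nonreal points, where it has no probabilistic
meaning. The second needs high-order differences of the very sequence that is
to be estimated. These hypotheses are usually derived from an explicit formula
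or a functional equation, one problem at a time; see \cite{JS,HFZ,Z}.
Conditions of first order, such as monotonicity \cite{Joh} or the classical
Tauberian conditions \cite{Kor}, are easier to check but give only the leading
term. For arbitrary sequences this cannot be helped. If $A_m=(-1)^m/(m+1)$,
then $\Delta A_m=O(1/m)$ and all derivatives of $f$ are exponentially small,
so that $|\Rem_k(n)|\sim1/n$ for every $k$.

The sequences met in applications, however, come from statistics of a random
sample. We show that for such sequences a first-order condition does control
the whole expansion.

\subsection{Pivotal points and depoissonization}
Write $[m]=\{1,\dots,m\}$. A \emph{statistic} is a family $X=(X_I)$ of random
elements of a standard Borel space, indexed by the finite sets $I$ of positive
integers, with the following property: if $|I|=m$, then the increasing
bijection $I\to[m]$ carries the law of $(X_J)_{J\subset I}$ to that of
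$(X_J)_{J\subset[m]}$. The basic example is an arbitrary measurable function
$X_I$ of $(\xi_i)_{i\in I}$, listed in order, where $\xi_1,\xi_2,\dots$ are
independent and identically distributed. An index $i\in I$ is \emph{pivotal}
if $X_{I\setminus\{i\}}\ne X_I$, and $s(I)$ is the number of pivotal indices.
We abbreviate $X_m=X_{[m]}$ and $s_m=s([m])$, and take $\eta(x)$ independent
of $X$. The letters $C$ and $C_0$ denote absolute constants.

\begin{thm}\label{thm:main}
Let $X$ be a statistic, let $\phi$ be a real measurable function with
$|\phi|\le1$, and put $A_m=\Ex\phi(X_m)$. Let $n\ge2$, and let $W\ge0$ be a
random variable such that
\[
\Pr(s_{\eta(x)}>y)\le\Pr(W>y)\qquad(n/2\le x\le n,\ y\ge0).
\]
Then for every $k\ge1$,
\begin{equation}\label{eq:main}
E(f^{(k)};n)\le\Bigl(\frac{Ck^2}{n}\Bigr)^k\Ex W^k,
\qquad
|\Rem_k(n)|\le33\Bigl(\frac{Ck^2}{\sqrt n}\Bigr)^k\Ex W^k .
\end{equation}
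\end{thm}

The bound does not depend on $\phi$, so it is an expansion of the law of $X_n$
in total variation. The hypothesis concerns only the Poisson model, at real
intensities, and only the deletion of one point at a time. If all moments of
$W$ correspond to a scale $w=o(\sqrt n)$, that is, $\Ex W^k=O_k(w^k)$, we obtain
a complete asymptotic expansion with $\Rem_{2r}(n)=O((w^2/n)^r)$.
Appendix~\ref{app} shows that this order is attained for every $r$, and that
even $A_n-f(n)\to0$ can fail when $w$ is of order $\sqrt n$.
Theorem~\ref{thm:real} below treats unbounded statistics. By
\cite[Theorem 1.6]{Z}, the second bound in \eqref{eq:main}, multiplied by $k$,
also holds for the Ramanujan-type remainder
$f(n)-\sum_{j<k}\Delta^jA_n\,\tau_j(-n)/j!$.

A deterministic bound on the number of pivotal points gives the complex-plane
conditions \eqref{eq:JS} as well.

\begin{thm}\label{thm:complex}
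Let $X$, $\phi$ and $A_m$ be as in Theorem~\ref{thm:main}, and suppose that
$s_m\le w$ almost surely for all $m$, where $w\ge1$. Put
$\varepsilon=1/(240w)$. Then
\[
|f(z)|\le2\quad(|\arg z|\le\varepsilon),\qquad
|e^zf(z)|\le2e^{|z|\cos\varepsilon}\quad(\varepsilon\le|\arg z|\le\pi),
\]
and $|\Rem_k(n)|\le33\,k!\,(120w/\sqrt n)^k$ for all $n\ge2$ and $k\ge1$.
\end{thm}

The order $1/w$ of the angle is again optimal.

For a large class of problems nothing remains to be checked. Let the $\xi_i$ be
independent and identically distributed in any measurable space. A
\emph{first-order formula} is built from equalities $i=j$ and relations
$(\xi_{i_1},\dots,\xi_{i_a})\in\rho$, with $\rho$ measurable, by Boolean
connectives and by quantifiers ranging over the indices of the sample. Examples
are ``no point is at distance more than $r$ from all the others'', ``$\xi_i$ is
a Pareto maximum'' and, by Carath\'eodory's theorem, ``$\xi_i$ is a vertex of
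the convex hull''.

\begin{thm}\label{thm:FO}
Let $\Phi$ be a first-order formula with $l\ge0$ free variables. Let $A_m$ be
the expected number of $l$-tuples of distinct indices that satisfy $\Phi$ in a
sample of size $m$; for $l=0$ this is the probability of $\Phi$. There is a
constant $D=D(\Phi)$ such that for every $k\ge1$ and $n\ge2$,
\[
\Rem_k(n)=O\bigl(n^{l-k/2}(\log n)^{Dk}\bigr).
\]
Neither $D$ nor the implied constant depends on the law of the $\xi_i$ or on
the sets $\rho$.
\end{thm}

A power of such a count is a linear combination of counts of the same kind, so
the theorem covers all moments.

These results have a definite boundary. They say nothing about the law of a
statistic that typically has $\sqrt n$ or more pivotal points. This excludes
the laws, though not the moments, of most additive parameters. It also excludes
the longest increasing subsequence of a uniform permutation \cite{Bor}, which
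lies at the threshold.

\subsection{The underlying combinatorial inequality}
Let $G$ be a real function on the subsets of $[m]$. For disjoint $S$ and $T$
put
\[
D_SG(T)=\sum_{U\subset S}(-1)^{|S\setminus U|}G(T\cup U),
\]
and call $S$ \emph{active at $T$} if $D_SG(T)\ne0$. Let $\sigma(T)$ be the
number of active singletons at $T$, and let $N_k(G)$ be the number of
$k$-element sets active at $\varnothing$. Let $\theta_1,\dots,\theta_m$ be
independent standard exponential variables, and put $Z_t=\{i:\theta_i\le t\}$.

\begin{thm}\label{thm:comb}
For every $G$ and every $k\ge1$,
\begin{equation}\label{eq:comb}
N_k(G)\le(C_0k)^k\int_0^{1/2}
\Ex\,\frac{\sigma(Z_t)^{k+1}}{(1+t\sigma(Z_t))^k}\,dt .
\end{equation}
If $\sigma(T)\le w$ for all $T$, where $w\ge1$, then $N_k(G)\le(60w)^k$.
\end{thm}

This has a consequence outside depoissonization. For
$g:\{0,1\}^m\to\{-1,1\}$, let $\sens(\omega)$ be the number of coordinates of
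$\omega$ whose change alters $g$. Let $\hat g(U)$ be the Fourier--Walsh
coefficients of $g$, and let $\Ex_p$ refer to independent bits with mean $p$.

\begin{cor}\label{cor:bool}
For $k\ge1$ and $0<p<1$,
\[
\Bigl|\frac{d^k}{dp^k}\Ex_pg\Bigr|\le
\Bigl(\frac{Ck^2}{p(1-p)}\Bigr)^k\Ex_p\sens^k,
\qquad
\sum_U|U|^k\hat g(U)^2\le(Ck^2)^k\,\Ex_{1/2}\sens^k .
\]
\end{cor}

The second inequality, with some constant depending only on $k$, was
conjectured by Gopalan, Servedio, Tal and Wigderson \cite{GSTW} as a robust
form of the sensitivity conjecture. We know of no earlier proof.

The work closest to Theorem~\ref{thm:comb} is \cite{GSTW} itself. It bounds the
Fourier moments by powers of the \emph{maximum} of $\sens$, through a switching
lemma for functions of small maximal sensitivity. Inequality \eqref{eq:comb}
uses only averages, and only changes in one direction, which is why deletions
suffice in Theorem~\ref{thm:main}. Several other ideas have precedents.
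Lemma~\ref{lem:active} is the decision-tree recursion behind H\aa stad's
switching lemma \cite{Has}, and Lemma~\ref{lem:kraft} counts by decoding, as
does Razborov's proof of it \cite{Raz}. Kenyon and Kutin \cite{KK} bounded the
number of disjoint sensitive blocks of given size by a power of the maximal
sensitivity, and stability under one-sided noise was used in \cite{GNSTW}. At
first order, counting pivotal points is the idea of Russo's formula and of the
sampling lemma \cite{GW}, and one-point perturbations are used for
leading-order depoissonization in \cite{PY}.

Section~\ref{sec:count} proves Theorem~\ref{thm:comb}, and
Section~\ref{sec:direct} derives Theorems~\ref{thm:main} and~\ref{thm:complex}.
Section~\ref{sec:pivotal} gives ways of bounding the number of pivotal points
and proves Theorem~\ref{thm:FO}. Section~\ref{sec:appl} contains applications,
including Corollary~\ref{cor:bool}. The examples establishing optimality are in
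Appendix~\ref{app}.

\section{Counting higher-order differences}\label{sec:count}
Fix $G$ and $k\ge1$. For each $T$, the process $T\cup Z_t$ is a Markov chain in
which every missing element enters at rate one, so the value of $G$ changes at
rate $\sigma$. Hence, for any family $\mathcal B$ of sets, the expected number
of changes during $(t_0,t_1]$ that start from a member of $\mathcal B$ is
\begin{equation}\label{eq:rate}
\int_{t_0}^{t_1}\Ex\bigl[\sigma(T\cup Z_t)\,;\,T\cup Z_t\in\mathcal B\bigr]\,dt .
\end{equation}

\subsection{Blocks and active sets}
A \emph{block at $T$} is an inclusion-minimal set $B\subset[m]\setminus T$ with
$G(T\cup B)\ne G(T)$. Given a family $\mathcal C$ of subsets of $[m]$, we call
a set $S$ disjoint from $T$ \emph{admissible at $T$} if
$T\cup U\in\mathcal C$ for all $U\subset S$.

\begin{lem}\label{lem:active}
Suppose that for every $T$ and $1\le b\le k$ there are at most $M^b$ admissible
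blocks of size $b$ at $T$. Then for every $T$ and $0\le j\le k$ there are at
most $(4M)^j$ admissible active sets of size $j$ at $T$.
\end{lem}

\begin{proof}
We use induction on $j$, the case $j=0$ being trivial. Let $S\ne\varnothing$ be
admissible and active at $T$. Then $G(T\cup U)$ is not constant for
$U\subset S$, so $S$ contains a block $B$ at $T$, and $B$ is admissible. Since
\begin{equation}\label{eq:split}
D_SG(T)=\sum_{U\subset B}(-1)^{|B\setminus U|}D_{S\setminus B}G(T\cup U),
\end{equation}
there is $U\subset B$ such that $S\setminus B$ is active at $T\cup U$. It is
also admissible there. The number of choices of $B$, $U$ and $S\setminus B$ is
at most $\sum_{b=1}^jM^b2^b(4M)^{j-b}\le(4M)^j$.
\end{proof}

The next lemma bounds the number of blocks. Its point is that a block hidden
among random elements can be found again.

\begin{lem}\label{lem:kraft}
Fix $T$ and $0\le t_0<t_1$. For a block $B$ at $T$, let $\pi(B)$ be the
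probability that
\begin{equation}\label{eq:frozen}
G\bigl(T\cup B'\cup(Z_t\setminus B)\bigr)=G(T\cup B')
\end{equation}
for all $t\in[t_0,t_1]$ and all $B'\subset B$ with $|B'|\ge|B|-1$. Then
\[
\sum_{B}(e^{-t_0}-e^{-t_1})^{|B|}\,\pi(B)\le1,
\]
the sum being over all blocks at $T$.
\end{lem}

\begin{proof}
Consider the following procedure. Start with the set $T\cup Z_{t_1}$, and
examine the elements $i\notin T$ with $\theta_i\in(t_0,t_1]$ in decreasing
order of $\theta_i$. Remove $i$ from the current set if this leaves the value
of $G$ unchanged, and retain it otherwise. Output the examined elements that
were retained.

Let $\mathcal E_B$ be the event that \eqref{eq:frozen} holds for all the stated
$t$ and $B'$, and that $\theta_j\in(t_0,t_1]$ for every $j\in B$. These two
requirements are independent, so $\Pr(\mathcal E_B)$ is the summand belonging
to $B$. We claim that on $\mathcal E_B$ the output is $B$. The events
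$\mathcal E_B$ are then disjoint, which proves the lemma.

We check by induction that, when $i$ is examined, the current set is
$T\cup B\cup(Z_{\theta_i}\setminus B)$. If $i\notin B$, then by
\eqref{eq:frozen} with $B'=B$ the value is $G(T\cup B)$ both with and without
$i$, so $i$ is removed. If $i\in B$, then by \eqref{eq:frozen} with
$B'=B\setminus\{i\}$ its removal would give the value $G(T\cup B')$. By
minimality of $B$ this equals $G(T)\ne G(T\cup B)$, so $i$ is retained.
\end{proof}

\begin{proof}[Proof of the second assertion of Theorem~\ref{thm:comb}]
Take $t_0=0$ and $t_1=1/w$, and let $|B|=b$. Transitions of the chain
$Z_t\setminus B$ that alter one of the $b+1$ values in \eqref{eq:frozen} occur
at total rate at most $(b+1)w$. Hence $\pi(B)\ge e^{-b-1}$. As
$1-e^{-1/w}\ge1/(2w)$, Lemma~\ref{lem:kraft} shows that there are at most
$e^{b+1}(2w)^b\le(15w)^b$ blocks of size $b$ at any $T$. Apply
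Lemma~\ref{lem:active}, with $\mathcal C$ the family of all sets.
\end{proof}

\subsection{Stable sets}
Without a uniform bound on $\sigma$, each set has its own time scale. Put
\[
\epsilon=\frac1{24k},\qquad
\mathcal D=\Bigl\{\frac14,\frac18,\frac1{16},\dots\Bigr\}.
\]
Let $u_T(t)$ be the probability that $G(T\cup Z_v)$ is not constant for
$v\in[t,2t]$. For $\delta\in\mathcal D$, call $T$ \emph{$\delta$-stable} if
$u_T(t)\le\epsilon$ for all $t\in\mathcal D$ with $t\le\delta$. Since
$u_T(t)\le mt$, every set is $\delta$-stable for small $\delta$.

The definition allows an error $\epsilon$ at each of many scales. It is
essential that these errors do not accumulate.

\begin{lem}\label{lem:stable}
If $T$ is $\delta$-stable, then with probability at least $1-3\epsilon$ we have
$G(T\cup Z_t)=G(T)$ for all $t\in[\delta,2\delta]$.
\end{lem}

\begin{proof}
Put $q(t)=\Pr(G(T\cup Z_t)\ne G(T))$. Let $t\in\mathcal D$, $t\le\delta$, and
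let $Z'_t$ be an independent copy of $Z_t$. Each of the pairs
$(Z_t,Z_t\cup Z_t')$ and $(Z'_t,Z_t\cup Z_t')$ has the law of $(Z_t,Z_{2t})$.
Comparing $G(T\cup Z_t)$ and $G(T\cup Z'_t)$ with $G(T\cup Z_t\cup Z'_t)$, we
obtain
\[
2q(t)(1-q(t))\le\Pr\bigl(G(T\cup Z_t)\ne G(T\cup Z'_t)\bigr)\le2\epsilon .
\]
Thus either $q(t)\le2\epsilon$ or $q(t)\ge1-2\epsilon$. The first alternative
holds for small $t$. Since $q(2t)\le q(t)+\epsilon$ and
$3\epsilon<1-2\epsilon$, it holds for all $t\le\delta$ in $\mathcal D$. The
failure probability in the lemma is therefore at most
$q(\delta)+u_T(\delta)\le3\epsilon$.
\end{proof}

\begin{lem}\label{lem:codeg}
Let $\delta\in\mathcal D$ and $|J|\le k$. Among the $k$-element sets $S$ that
are active at $\varnothing$ and all of whose subsets are $\delta$-stable, at
most $2^{|J|}(16/\delta)^{k-|J|}$ contain $J$.
\end{lem}

\begin{proof}
Let $\mathcal C$ be the family of $\delta$-stable sets. Take $t_0=\delta$ and
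$t_1=2\delta$ in Lemma~\ref{lem:kraft}, and let $B$ be an admissible block at
$T$ of size $b\le k$. For $B'=B$, condition \eqref{eq:frozen} fails with
probability at most $3\epsilon$, by Lemma~\ref{lem:stable}. For
$B'=B\setminus\{j\}$, the set in \eqref{eq:frozen} equals $T\cup B'\cup Z_t$ on
the event $\theta_j>2\delta$. This event is independent of the process
$Z_t\setminus B$ and has probability $e^{-2\delta}\ge1/2$. So the condition
fails with probability at most $6\epsilon$. Consequently
$\pi(B)\ge1-6(k+1)\epsilon\ge1/2$.

Since $e^{-\delta}-e^{-2\delta}\ge\delta/2$, there are at most
$2(2/\delta)^b\le(4/\delta)^b$ admissible blocks of size $b$ at $T$. By
Lemma~\ref{lem:active}, at most $(16/\delta)^j$ sets of size $j\le k$ are
admissible and active at any given set. Finally, if $S\supset J$ is as in the
statement, then \eqref{eq:split} with $J$ in place of $B$ shows that
$S\setminus J$ is admissible and active at one of the $2^{|J|}$ subsets of $J$.
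\end{proof}

\subsection{The general estimate}
\begin{proof}[Proof of inequality \eqref{eq:comb}]
For a $k$-element set $S$ active at $\varnothing$, take the largest
$\delta\in\mathcal D$ such that all subsets of $S$ are $\delta$-stable. This
splits the active sets into classes $\mathcal F_\delta$, and
$N_k(G)=\sum_\delta|\mathcal F_\delta|$.

\emph{Step 1: a detectable event.} We define an event $\mathcal H_\delta$, and
a subset $T_S\subset S$ for each $S\in\mathcal F_\delta$, such that
\begin{equation}\label{eq:planted}
\Pr(\mathcal H_\delta\mid T_S\subset Z_{2\delta})\ge\epsilon/2 .
\end{equation}
Note that, given $T_S\subset Z_{2\delta}$, the process $(Z_t)_{t\ge2\delta}$
has the law of $(T_S\cup Z_t)_{t\ge2\delta}$.

If $\delta<1/4$, maximality of $\delta$ gives $T_S\subset S$ with
$u_{T_S}(2\delta)>\epsilon$. Let $\mathcal H_\delta$ be the event that, at some
time in $I_\delta:=(2\delta,4\delta]$, the value $G(Z_t)$ changes by a
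transition from a set with $\sigma\ge\epsilon/(4\delta)$. For the chain
$T_S\cup Z_t$, formula \eqref{eq:rate} shows that a change during $I_\delta$
from a set with $\sigma<\epsilon/(4\delta)$ has probability at most
$\epsilon/2$. This proves \eqref{eq:planted}.

If $\delta=1/4$, choose $T_S\subset S$ with $G(T_S)\ne G(\varnothing)$, which
is possible because $S$ is active. Put
$\mathcal H_{1/4}=\{G(Z_{1/2})\ne G(\varnothing)\}$ and $I_{1/4}=(0,1/2]$. By
Lemma~\ref{lem:stable}, the probability in \eqref{eq:planted} is at least
$1-3\epsilon$.

\emph{Step 2: the size of a class.} Let $Z'$ be a copy of $Z_{2\delta}$
independent of the process $(Z_t)$, and put
\[
Y_S=\mathbf 1\{T_S\subset Z_{2\delta},\ S\setminus T_S\subset Z'\},
\qquad Y=\sum_{S\in\mathcal F_\delta}Y_S .
\]
With $p=1-e^{-2\delta}\in[\delta,2\delta]$ we have
$\Ex Y=p^k|\mathcal F_\delta|$ and
$\Pr(Y_{S'}=1\mid Y_S=1)\le p^{|S'\setminus S|}$. Sorting the sets $S'$ by
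$J=S'\cap S$ and using Lemma~\ref{lem:codeg}, we get
\[
\Ex[Y\mid Y_S=1]\le\sum_{J\subset S}2^{|J|}(16p/\delta)^{k-|J|}\le34^k .
\]
Hence $\Ex Y^2\le34^k\,\Ex Y$. By \eqref{eq:planted} and the Cauchy--Schwarz
inequality,
\[
\frac{\epsilon^2}{4}(\Ex Y)^2\le\bigl(\Ex[Y;\mathcal H_\delta]\bigr)^2
\le34^k\,\Ex Y\cdot\Pr(\mathcal H_\delta),
\]
so that
\begin{equation}\label{eq:class}
|\mathcal F_\delta|\le4\epsilon^{-2}34^k\,\delta^{-k}\,\Pr(\mathcal H_\delta).
\end{equation}

\emph{Step 3: summation over the scales.} Put $\lambda=\epsilon/(4\delta)$ if
$\delta<1/4$, and $\lambda=1$ if $\delta=1/4$. By \eqref{eq:rate},
\[
\Pr(\mathcal H_\delta)\le
\int_{I_\delta}\Ex[\sigma(Z_t);\,\sigma(Z_t)\ge\lambda]\,dt .
\]
For $t\in I_\delta$ and $\sigma\ge\lambda$ we have, in both cases,
$1/\sigma+t\le8\delta/\epsilon$. Therefore
\[
\delta^{-k}\Pr(\mathcal H_\delta)\le\Bigl(\frac8\epsilon\Bigr)^k
\int_{I_\delta}\Ex\,\frac{\sigma(Z_t)^{k+1}}{(1+t\sigma(Z_t))^k}\,dt .
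\]
The intervals $I_\delta$ lie in $(0,1/2]$ and cover each point at most twice.
Summing \eqref{eq:class} gives \eqref{eq:comb} with the factor
$8\epsilon^{-2}(272/\epsilon)^k=4608k^2(6528k)^k$, which is at most $(C_0k)^k$.
\end{proof}

We shall combine \eqref{eq:comb} with the fact that $y^{k+1}(1+ty)^{-k}$
increases with $y\ge0$, and that
\begin{equation}\label{eq:int}
\int_0^\infty\frac{y^{k+1}}{(1+ty)^k}\,dt=\frac{y^k}{k-1}\qquad(k\ge2).
\end{equation}

\section{Depoissonization estimates}\label{sec:direct}
\subsection{Estimates on the positive axis}
In this subsection $X$ is a real-valued statistic such that
$\sum_m\Ex|X_m|x^m/m!$ is finite for all $x$, and $A_m=\Ex X_m$. Put
\[
V(I)=\sum_{i\in I}|X_I-X_{I\setminus\{i\}}|,\qquad V_m=V([m]).
\]
Let $G_m(T)=X_{[m]\setminus T}$ for $T\subset[m]$, and
\[
M_k(m)=\sum_{S\subset[m],\,|S|=k}|D_SG_m(\varnothing)| .
\]

\begin{lem}\label{lem:transfer}
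For $m\ge0$, $k\ge1$ and $x>0$,
\[
\binom{m+k}{k}|\Delta^kA_m|\le\Ex M_k(m+k),\qquad
E(f^{(k)};x)\le\frac{k!}{x^k}\,\Ex M_k(\eta(x)).
\]
\end{lem}

\begin{proof}
The mean of $X_I$ is $A_{|I|}$. So for every $k$-element set $S\subset[m+k]$,
\[
\Ex D_SG_{m+k}(\varnothing)=(-1)^k\Delta^kA_m .
\]
This gives the first inequality. The second follows from it, because
\begin{equation}\label{eq:shift}
\Pr(\eta(x)=m)\binom{m+k}{k}^{-1}=\frac{k!}{x^k}\Pr(\eta(x)=m+k).
\end{equation}
\end{proof}

\begin{thm}\label{thm:real}
For $k\ge1$ and $x>0$,
\[
E(f^{(k)};x)\le\Bigl(\frac{2C_0k^2}{x}\Bigr)^k\int_0^{1/2}
\Ex\biggl[V_{\eta(xe^{-t})}
\Bigl(\frac{s_{\eta(xe^{-t})}}{1+t\,s_{\eta(xe^{-t})}}\Bigr)^k\biggr]dt .
\]
\end{thm}

\begin{proof}
Fix $m$ and a realization of $X$. For real $y$ let
$G^y(T)=\mathbf 1\{G_m(T)>y\}$, and let $\sigma^y(T)$ count its active
singletons. For $|S|=k\ge1$,
\[
D_SG_m(\varnothing)=\int_{\mathbb R}D_SG^y(\varnothing)\,dy,
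\qquad |D_SG^y(\varnothing)|\le2^k .
\]
Hence $M_k(m)\le2^k\int N_k(G^y)\,dy$. Moreover,
\[
\sigma^y(T)\le s([m]\setminus T),\qquad
\int_{\mathbb R}\sigma^y(T)\,dy=V([m]\setminus T).
\]
Apply \eqref{eq:comb} to each $G^y$ and integrate over $y$. With
$J_t=[m]\setminus Z_t$, and with the expectation taken over $Z_t$ only, this
gives
\[
M_k(m)\le(2C_0k)^k\int_0^{1/2}
\Ex\biggl[V(J_t)\Bigl(\frac{s(J_t)}{1+t\,s(J_t)}\Bigr)^k\biggr]dt .
\]
Now take $m=\eta(x)$ and average over $X$ as well. Then $|J_t|$ is Poisson with
mean $xe^{-t}$. Given $J_t$, the pair $(V(J_t),s(J_t))$ has the law of
$(V_j,s_j)$ with $j=|J_t|$. Lemma~\ref{lem:transfer} and $k!\le k^k$ complete
the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Consider the real statistic $\phi(X)$. It has at most $s(I)$ pivotal indices in
$I$, and $V(I)\le2s(I)$. For $k=1$ we have $M_1(m)=V_m$, so
Lemma~\ref{lem:transfer} gives $E(f';n)\le2\,\Ex W/n$. For $k\ge2$ we use
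Theorem~\ref{thm:real}. Since $ne^{-t}\in[n/2,n]$ for $0\le t\le1/2$, the
integral there is at most
\[
2\,\Ex\int_0^{1/2}\frac{W^{k+1}}{(1+tW)^k}\,dt\le2\,\Ex W^k,
\]
by \eqref{eq:int}. This proves the first bound in \eqref{eq:main}. The second
follows from Theorem~\ref{thm:Z}.
\end{proof}

\subsection{Estimates in the complex plane}
\begin{proof}[Proof of Theorem~\ref{thm:complex}]
Almost surely $s(I)\le w$ for all $I$. For the statistic $\phi(X)$, the second
assertion of Theorem~\ref{thm:comb} gives $M_k(m)\le2^k(60w)^k$. By
Lemma~\ref{lem:transfer},
\begin{equation}\label{eq:analytic}
|\Delta^kA_m|\le(120w)^k\binom{m+k}{k}^{-1},\qquad
E(f^{(k)};x)\le k!\Bigl(\frac{120w}{x}\Bigr)^k ,
\end{equation}
and both bounds are trivially true for $k=0$. The estimate for $\Rem_k(n)$ now
follows from Theorem~\ref{thm:Z}.

For complex $\zeta\ne0$ we have
$|f^{(k)}(\zeta)|\le e^{|\zeta|-\operatorname{Re}\zeta}E(f^{(k)};|\zeta|)$. If
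$|\alpha|\le\varepsilon$, then $|\zeta e^{i\alpha}-\zeta|\le\varepsilon|\zeta|$,
and Taylor's series at $\zeta$ yields
\[
|f(\zeta e^{i\alpha})|\le e^{|\zeta|-\operatorname{Re}\zeta}
\sum_{k\ge0}(120w\varepsilon)^k=2e^{|\zeta|-\operatorname{Re}\zeta}.
\]
Let $z=re^{i\vartheta}$; by symmetry we may assume $0\le\vartheta\le\pi$. If
$\vartheta\le\varepsilon$, take $\zeta=r$ to get $|f(z)|\le2$. Otherwise take
$\zeta=ze^{-i\varepsilon}$, which gives
\[
|e^zf(z)|\le2\exp\bigl(r(1+\cos\vartheta-\cos(\vartheta-\varepsilon))\bigr).
\]
It remains to observe that, for $\varepsilon\le\vartheta\le\pi$,
\[
\cos(\vartheta-\varepsilon)-\cos\vartheta
=2\sin\Bigl(\vartheta-\frac\varepsilon2\Bigr)\sin\frac\varepsilon2
\ge2\sin^2\frac\varepsilon2=1-\cos\varepsilon .\qedhere
\]
\end{proof}

\section{Estimating the number of pivotal points}\label{sec:pivotal}
\subsection{Elementary sufficient conditions}
Two simple observations cover many cases.
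\begin{enumerate}
\item \emph{Witnesses.} Suppose that $X_I$ is real and nondecreasing in $I$.
Call $J\subset I$ a witness if $X_J=X_I$. Every pivotal index belongs to every
witness, so $s(I)\le|J|$.
\item \emph{Moments.} Suppose that $\Ex s_{\eta(x)}^{k+1}\le w^{k+1}$ for
$n/2\le x\le n$. By Markov's inequality, Theorem~\ref{thm:main} applies to a
variable $W$ with $\Pr(W>y)=\min\{1,(w/y)^{k+1}\}$, for which
\begin{equation}\label{eq:pareto}
\Ex W^k=(k+1)w^k .
\end{equation}
\end{enumerate}

\subsection{Bounds derived from logical definitions}
We use two classical results on a Boolean function $g$ of $m$ bits. First, the
maximum of $\sens$ is at most $2(\deg g)^2$, where $\deg g$ is the degree of
$g$ as a real multilinear polynomial \cite{NS}. Second, let $g$ be computed by
a circuit of depth $d$ with $M$ AND and OR gates of unbounded fan-in, acting on
the bits and their negations. Then for each integer $t\ge1$ there is
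$p\ge(10t)^{-d}$ with the following property. If each bit is independently left
free with probability $p$ and is otherwise fixed uniformly at random, then the
restricted function has degree greater than $t$ with probability at most
$M2^{-t}$. This is the form of H\aa stad's lemma given in \cite{LMN}.

\begin{proof}[Proof of Theorem~\ref{thm:FO}]
Adjoin $l$ further independent points to the sample indexed by $I$. Let $Y_I$
be the indicator that these $l$ points satisfy $\Phi$ in the enlarged sample.
Then $Y$ is a statistic. If $h$ is the Poisson transform of $(\Ex Y_m)$, then
\[
A_m=m(m-1)\cdots(m-l+1)\,\Ex Y_{m-l},\qquad f(x)=x^lh(x).
\]

Generate a Poisson sample of intensity $x$ from one of intensity $2x$ by
keeping each point according to a fair bit. Condition on the larger sample, of
size $m$, and on the $l$ extra points. The value of $Y$ becomes a function $g$
of the vector $\omega$ of the $m$ bits, and the number of pivotal points is at
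most $\sens(\omega)$. Replace each quantifier $\exists i\,\Psi(i)$ by
$\bigvee_i(\omega_i\wedge\Psi(i))$, with $\omega_i=1$ for the extra points, and
treat universal quantifiers dually. This shows that $g$ has a circuit of depth
$d$ and size $M\le K(m+2)^K$, where $d$ and $K$ depend only on the syntax of
$\Phi$.

Choose the free bits of the random restriction independently of $\omega$, and
fix the others at their values in $\omega$. Given $\omega$, the number of free
coordinates at which $g$ is sensitive is binomial with parameters
$\sens(\omega)$ and $p$. If $\sens(\omega)\ge3t^2/p$, this number exceeds
$2t^2$ with probability at least $1/2$, and then the restricted function has
degree greater than $t$. Therefore
\[
\Pr\bigl(\sens(\omega)\ge3\cdot10^dt^{d+2}\bigr)\le2M2^{-t}.
\]
Fix $q\ge1$ and take $t=\lceil\log_2(M(m+2)^q)\rceil$. As $\sens\le m$, we get
$\Ex\sens^q=O((\log(m+2))^{Dq})$ with $D=d+2$. Averaging over $m$ shows that
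the pivotal count of $Y$ satisfies $\Ex s_{\eta(x)}^q=O((\log n)^{Dq})$ for
$x\le n$.

By \eqref{eq:main} and \eqref{eq:pareto},
$E(h^{(j)};n)=O(n^{-j}(\log n)^{Dj})$ for every $j\ge1$, and this is trivial for
$j=0$. The operator $E$ is subadditive, and multiplying its argument by $x^a$
multiplies its value at $n$ by $n^a$. Leibniz's rule therefore gives
$E(f^{(k)};n)=O(n^{l-k}(\log n)^{Dk})$. Apply Theorem~\ref{thm:Z}.
\end{proof}

\section{Applications}\label{sec:appl}
\subsection{Heights of digital trees}
Let $\xi_1,\xi_2,\dots$ be independent infinite strings with an arbitrary common
nonatomic law. In a digital search tree, each string in turn follows its
letters from the root and occupies the first vacant node. The height is the
largest depth of an occupied node, and is $-1$ for the empty tree. The height
of a PATRICIA trie is the largest number of branching nodes on a path from the
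root in the prefix tree of the strings. For memoryless sources these heights
have been studied by analytic means \cite{DFHN,DMS}. The next result needs no
structure of the source.

\begin{prop}
Let $H_m$ be either of these heights for $m$ strings.
\begin{enumerate}
\item For every $h\ge0$, the conclusions of Theorem~\ref{thm:complex} hold for
$A_m=\Pr(H_m\ge h)$ with $w=h+1$.
\item Suppose that, for all $h$, the strings $\xi_1$ and $\xi_2$ share a prefix
of length $h$ with probability at most $K\rho^h$, where $\rho<1$. Then for
$A_m=\Ex\phi(H_m)$, uniformly in $|\phi|\le1$,
\[
\Rem_{2r}(n)=O\bigl((\log^2n/n)^r\bigr)\qquad(r\ge1).
\]
\end{enumerate}
\end{prop}

\begin{proof}
In a digital search tree, the node $a_1\cdots a_h$ is filled by the first
string with this prefix that arrives after its parent is filled. By induction,
it is occupied exactly when there are indices $i_0<\dots<i_h$ such that
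$\xi_{i_j}$ begins with $a_1\cdots a_j$ for each $j$. In a PATRICIA trie, a
path with $h$ branching nodes is produced by $h+1$ of the strings. In both
cases the height is nondecreasing in the sample, and the event $H\ge h$ has a
witness of size at most $h+1$. This proves the first assertion.

For the second, we may take $W=H_{\eta(n)}+1$. If the height exceeds $h$, then
two strings share a prefix of length $h$. So
$\Pr(H_{\eta(n)}>h)\le n^2K\rho^h$ and $\Ex W^{2r}=O(\log^{2r}n)$.
\end{proof}

\subsection{Occupancy and Stirling numbers}
In the next example every witness may contain almost $n$ points, while few
points are pivotal. Throw $m$ balls independently into finitely many boxes with
probabilities $p_j>0$, and let $A_m$ be the probability that no box is empty.
Then $f(x)=\prod_j(1-e^{-xp_j})$. For equal probabilities $A_m$ is a normalized
Stirling number of the second kind, for which expansions with relative error
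bounds are given in \cite{HLZ,Z}.

\begin{prop}
For $n\ge4$ we have $\Rem_{2r}(n)=O((\log^2n/n)^r)$, with an implied constant
that depends only on $r$.
\end{prop}

\begin{proof}
Let $x\ge2$ and $y_j=xp_j$. If some box is empty, no ball is pivotal. Given
that no box is empty, $s_{\eta(x)}$ is the number of boxes with exactly one
ball. It is then a sum of independent indicators, with total mean
\[
\Lambda=\sum_j\frac{y_j}{e^{y_j}-1}\le\sum_j(1+y_j)e^{-y_j}.
\]
The boxes with $y_j>\log x$ contribute at most $3$ to the last sum, because
$\sum y_j=x$. The others contribute at most $(1+\log x)\log(1/f(x))$, because
$\sum e^{-y_j}\le\log(1/f(x))$. Hence, for each fixed $q$,
\[
\Ex s_{\eta(x)}^q=O\bigl(f(x)(1+\Lambda)^q\bigr)
=O\bigl(f(x)(1-\log f(x))^q\log^qx\bigr)=O(\log^qx).
\]
Use \eqref{eq:main} and \eqref{eq:pareto}.
\end{proof}

\subsection{Longest chains}
Let $L_m$ be the length of the longest coordinatewise increasing chain among
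$m$ independent points of $[0,1]^d$ with a common density bounded by $K$. For
$d\ge3$ no usable formula for the Poisson transform of its law is known.

\begin{prop}
If $d\ge3$ and $A_m=\Ex\phi(L_m)$, then uniformly in $|\phi|\le1$,
\[
\Rem_{2r}(n)=O\bigl(n^{-r(1-2/d)}\bigr)\qquad(r\ge1).
\]
\end{prop}

\begin{proof}
A longest chain is a witness, so we may take $W=L_{\eta(n)}$. The expected
number of chains of length $j$ is at most $(Kn)^j/j!^d\le(Ke^dn/j^d)^j$.
Therefore $\Ex W^{2r}=O(n^{2r/d})$.
\end{proof}

\subsection{Boolean functions}
\begin{proof}[Proof of Corollary~\ref{cor:bool}]
Let $\nabla_ig$ be the value of $g$ with $\omega_i=1$ minus its value with
$\omega_i=0$, and put $\nabla_S=\prod_{i\in S}\nabla_i$. Let $\omega$ and
$\omega'$ be independent vectors of independent bits with mean $p$. Define
$G(T)=g(\omega^T)$, where $\omega^T$ agrees with $\omega'$ on $T$ and with
$\omega$ elsewhere. Then $\sigma(T)\le\sens(\omega^T)$, and $\omega^{Z_t}$ has
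the law of $\omega$. By \eqref{eq:comb} and \eqref{eq:int}, or directly if
$k=1$,
\[
\Ex N_k(G)\le(C_0k)^k\,\Ex_p\sens^k .
\]
Let $|S|=k$. The event that $\omega$ and $\omega'$ differ throughout $S$ has
probability $(2p(1-p))^k$ and is independent of $\nabla_Sg(\omega)$. On this
event $D_SG(\varnothing)=\pm\nabla_Sg(\omega)$. It follows that
\begin{equation}\label{eq:bool}
\sum_{|S|=k}\Pr_p(\nabla_Sg\ne0)\le
\Bigl(\frac{C_0k}{2p(1-p)}\Bigr)^k\Ex_p\sens^k .
\end{equation}
The $k$th derivative of $\Ex_pg$ equals $k!\sum_{|S|=k}\Ex_p\nabla_Sg$, and
$|\nabla_Sg|\le2^k$. This gives the first inequality.

For $p=1/2$, Parseval's identity yields
\[
\sum_U\binom{|U|}{j}\hat g(U)^2
=4^{-j}\sum_{|S|=j}\Ex_{1/2}(\nabla_Sg)^2
\le\sum_{|S|=j}\Pr_{1/2}(\nabla_Sg\ne0).
\]
Now $|U|^k$ is a combination of the numbers $\binom{|U|}j$, $1\le j\le k$,
whose coefficients count surjections $[k]\to[j]$ and so sum to at most $k^k$.
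Since $\sens^j\le\sens^k$, the second inequality follows from \eqref{eq:bool}.
\end{proof}

\begin{appendices}
\section{Examples for which the estimates are sharp}\label{app}
Mark each $w$-element set of positive integers independently with probability
$1-e^{-\kappa}$, and let $X_I$ be the indicator that $I$ contains no marked set.
This is a statistic with $s_m\le w$ and $A_m=\Ex X_m=\exp(-\kappa\binom mw)$.
Fix $y>0$, let $w$ depend on $n$, and put
\[
\kappa=y\Big/\binom nw,\qquad g(u)=\exp(-ye^u).
\]

\begin{prop}
As $n\to\infty$, the following statements hold.
\begin{enumerate}
\item If $w\to\infty$ and $w=o(\sqrt n)$, then for every $r\ge1$,
\[
\Rem_{2r}(n)=\frac1{r!}\Bigl(-\frac{w^2}{2n}\Bigr)^r
\bigl(g^{(2r)}(0)+o(1)\bigr),
\]
and $g^{(2r)}(0)\ne0$ for all but finitely many $y$.
\item If $w\sim c\sqrt n$ with $c>0$, then $A_n-f(n)\to g(0)-\Ex g(c\mathcal N)$,
where $\mathcal N$ is standard normal. The limit is positive for small $y$.
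\item If $w$ is fixed, the functions $f$ are not uniformly bounded in any sector
$|\arg z|<\varepsilon$ with $\varepsilon>\pi/(2w)$.
\end{enumerate}
\end{prop}

\begin{proof}
For $m\ge w$ we have $A_m=g(\ell(m))$, where
\[
\ell(m)=\sum_{i=0}^{w-1}\log\frac{m-i}{n-i}.
\]

In the first case, uniformly for real $m=n+O(\sqrt n)$, we have $\ell(m)=o(1)$,
$\ell'(m)\sim w/n$, and $\ell^{(j)}(m)=O(w/n^j)=o((w/n)^j)$ for $j\ge2$. The
chain rule and the mean value theorem give
$\Delta^jA_m=(w/n)^j(g^{(j)}(0)+o(1))$ in this range. By \eqref{eq:analytic},
\eqref{eq:shift} and Chebyshev's inequality, the indices with
$|m-n|>K\sqrt n$ contribute $O(K^{-2}(w/n)^j)$ to
$f^{(j)}(n)=\Ex\Delta^jA_{\eta(n)}$. Letting $K\to\infty$, we find that
\[
f^{(j)}(n)=(w/n)^j\bigl(g^{(j)}(0)+o(1)\bigr).
\]
The generating function of the $\tau_j$ shows that
$\tau_{2r}(n)/(2r)!\sim(-n/2)^r/r!$ and $\tau_{2r+1}(n)=O(n^r)$, while
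$\Rem_{2r+2}(n)=O((w^2/n)^{r+1})$ by Theorem~\ref{thm:complex}. This proves the
formula. The quantity $e^yg^{(2r)}(0)$ is a nonzero polynomial in $y$.

In the second case $\ell(n+u\sqrt n)\to cu$ locally uniformly in $u$, and the
limit follows from the central limit theorem for $\eta(n)$. As $y\to0$ it is
asymptotic to $y(e^{c^2/2}-1)$.

In the third case $f(nx)\to\exp(-yx^w)$ for $x>0$, by the law of large numbers.
If the functions $f$ were uniformly bounded in the sector, Vitali's theorem
would show that $\exp(-yz^w)$ is bounded there, which is false.
\end{proof}
\end{appendices}

\end{document}
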